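\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cG{{\mathcal G}}
\def\cH{{\mathcal H}}
\def\cJ{{\mathcal J}}
\def\cL{{\mathcal L}}
\def\cP{{\mathcal P}}
\def\cU{{\mathcal U}}
\def\cV{{\mathcal V}}
\def\cW{{\mathcal W}}
\def\F{\mathbb{F}}
\def\K{\mathbb{K}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Sumsets in Subgroups of Arbitrary Finite Fields]{Sumsets in Multiplicative Subgroups of Arbitrary Finite Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a multiplicative subgroup of a finite field, of order larger than an absolute constant, is a nontrivial sumset if and only if it is the multiplicative group of a subfield. In any other subgroup a nontrivial sumset fills a proportion at most $3/4+o(1)$, which is sharp. No condition is imposed on the index or the characteristic. The main step is an inverse theorem: in every finite field, subfields are the only obstruction to a power saving over the square-root bound for sumsets in subgroups.
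\end{abstract}

\maketitle

\section{Introduction}

Let $\F_q$ be a finite field of characteristic $p$ and let $\cG\subseteq\F_q^*$ be a subgroup of order $t$. A sumset
$$
\cA+\cB=\{a+b~:~a\in\cA,\ b\in\cB\}
$$
is called {\it nontrivial\/} if both summands have at least two elements.

S\'ark\"ozy~\cite{Sark} conjectured that the quadratic residues modulo a large prime do not form a nontrivial sumset. Shparlinski~\cite{Shp} raised the question for arbitrary subgroups of finite fields and estimated the sizes of possible summands.

For $q=p$ the question is now settled. Shkredov~\cite{Shkr} treated small subgroups. Hanson and Petridis~\cite{HP} proved that
\begin{equation}
\label{eq:HP}
\#\cA\,\#\cB\le t
\end{equation}
whenever $\cA+\cB\subseteq\cG\ne\F_p^*$. Kalmynin~\cite{Kal} then proved S\'ark\"ozy's conjecture, and Rudnev and Tyrrell~\cite{RT} showed that a proper subgroup of $\F_p^*$ can be a nontrivial sumset only if $t=4$, see also~\cite{CYY}. Very recently Cochrane~\cite{Coch} has shown that the smaller set in~\eqref{eq:HP} has $O(t^{2/5})$ elements.

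These arguments need $t<p$, and~\eqref{eq:HP} is false in general fields. Yip~\cite{Yip} has obtained results on large subgroups of $\F_q^*$, but even the case of fixed index, known as the generalised S\'ark\"ozy conjecture, is recorded as open in~\cite{CochGAP}.

Here we answer the question in all finite fields, apart from subgroups of bounded order. By Theorem~\ref{thm:Decomp} below, if $\cG\cup\{0\}$ is not a field, then every nontrivial sumset $\cA+\cB\subseteq\cG$ satisfies
$$
\#(\cA+\cB)\le(3/4+o(1))t
$$
as $t\to\infty$, uniformly in $q$. We derive this from Theorem~\ref{thm:Inverse}. It says that if $\cA+\cB\subseteq\cG$, both sets have at least $t^\varepsilon$ elements, and $\#\cA\,\#\cB\ge t^{1-c(\varepsilon)}$, then $\cA$ and $-\cB$ lie almost entirely in one M\"obius image of a subfield $\K$ with $\K^*\subseteq\cG$.

The proof divides according to the base $p$ digits of $t$. If they have a long gap, we obtain a product identity on an algebraic curve and analyse its logarithmic derivative. If there is no gap and $p$ is large, we adapt the two-variable form of Stepanov's method from~\cite{Coch}, together with a multiplicity estimate of the kind used by Lewko~\cite{Lew}. If there is no gap and $p$ is small, we exchange blocks of digits of $t$ by interpolation. The idea of reading off a relation between $x$ and a Frobenius power of $x$ from a failure of Stepanov's method appears in work of Cochrane, Cochrane and Spencer~\cite{CCS}.

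As usual, $U\ll V$ and $U=O(V)$ mean that $|U|\le CV$ for a constant $C$. We mostly argue with sequences of examples in which $t\to\infty$ and $p$ may vary, and we pass to subsequences freely. We write $U\lesssim V$ if $U\le t^{o(1)}V$, and $U\approx V$ if $U\lesssim V\lesssim U$. We write $U\prec V$ if $U\le t^{-\eta}V$ for some fixed $\eta>0$. Thus we may always assume that $U\prec V$ or $V\lesssim U$. Implied constants may depend on the sequence and on fixed parameters.

The algebraic closure of $\F_p$ is denoted by $\F$. We use the Hasse derivatives $\partial^{[j]}T^n=\binom njT^{n-j}$, and Lucas' theorem, which for negative $n$ refers to the $p$-adic digits of $n$.

\section{Bounds of Character Sums}

The following estimates are standard. The first follows from the Cauchy inequality and the second from the Weil bound~\cite[Theorem~11.23]{IwKow}.

\begin{lem}
\label{lem:Char}
Let $\cA,\cB\subseteq\F_q$.

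{\rm (i)} For a nontrivial multiplicative character $\chi$ and complex weights $v_a,w_b$ of modulus $1$,
$$
\Bigl|\sum_{a\in\cA}\sum_{b\in\cB}v_aw_b\chi(a-b)\Bigr|\le(q\,\#\cA\,\#\cB)^{1/2}.
$$

{\rm (ii)} For distinct $b_1,\ldots,b_k\in\F_q$, the number of $x\in\F_q$ for which each $x+b_i$ lies in a prescribed coset of the subgroup of index $d$ is $qd^{-k}+O(kq^{1/2})$.
\end{lem}

We also need the Weil bound on curves.

\begin{lem}
\label{lem:Weil}
Let $Z$ be a smooth projective geometrically irreducible curve of genus $g$ over $\F_R$. Let $\varphi\in\F_{R^2}(Z)^*$ have conjugate $\overline\varphi$ over $\F_R(Z)$. Suppose that at some geometric point one of $\varphi,\overline\varphi$ has a simple zero and the other is a unit. Then for any nontrivial character $\chi$ of $\F_{R^2}^*$,
$$
\sum_{\zeta\in Z(\F_R)}\chi(\varphi(\zeta))\ll(g+\deg\varphi)R^{1/2},
$$
where zeros and poles of $\varphi$ are omitted.
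\end{lem}

Indeed, this is the trace sum of a tame sheaf of rank one, obtained from the Lang covering of the torus $\mathrm{Res}_{\F_{R^2}/\F_R}\mathbb{G}_m$. At the given point the inertia group maps onto $\F_{R^2}^*$, so the sheaf is geometrically nontrivial, see~\cite[Sections~1 and~3]{Del}.

\section{A Consequence of the Sum-Product Theorem}

\begin{lem}
\label{lem:SP}
Let $\varepsilon>0$ be sufficiently small and $t$ sufficiently large. If $\#(\cG\cap(\cG+\delta))\gg t^{1-\varepsilon}$ for some $\delta\ne0$, then there is a subfield $\K$ with
$$
\#\K\le t^{1+O(\varepsilon)}\qquad\text{and}\qquad\#(\cG\cap\K)\ge t^{1-O(\varepsilon)},
$$
where the constants in the exponents are absolute.
\end{lem}

\begin{proof}
The hypothesis holds for every shift in $\delta\cG$, so the additive energy of $\cG$ is $\gg t^{3-2\varepsilon}$. The Balog--Szemer\'edi--Gowers theorem gives a subset of size at least $t^{1-O(\varepsilon)}$ whose sumset has size at most $t^{1+O(\varepsilon)}$. Its product set lies in $\cG$. By the sum-product theorem~\cite[Theorem~2.55]{TV}, all but $t^{O(\varepsilon)}$ of its elements lie in a dilate of a subfield $\K$ of size at most $t^{1+O(\varepsilon)}$. This dilate meets $\cG$ in a coset of $\cG\cap\K$.
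\end{proof}

\section{Sublines and Critical Pairs}

For a finite field $\K\subseteq\F$, a {\it $\K$-subline\/} is a set $g(\PP^1(\K))$ with $g\in\mathrm{PGL}_2(\F)$. A $\K$-subline and a $\K'$-subline with three common points can be written with the same $g$, and so meet in a $(\K\cap\K')$-subline. By Lang's theorem, if $M$ is a M\"obius map and $R>1$ is a power of $p$, then the solutions of $x^R=M(x)$ form an $\F_R$-subline.

Let $p\nmid t$. Two disjoint finite sets $\cA,\cB\subseteq\F$ form a {\it $t$-pair\/} if
\begin{equation}
\label{eq:pair}
(a-b)^t=c(a)c'(b),\qquad a\in\cA,\ b\in\cB,
\end{equation}
for some functions $c,c'$. Equivalently, all cross-ratios
$$
\frac{(a-b)(a'-b')}{(a-b')(a'-b)}
$$
are $t$th roots of unity. So this property is symmetric in the two sets and is preserved by M\"obius maps. We always put $\alpha=\#\cA$ and $\beta=\#\cB$. A sequence of $t$-pairs is {\it critical\/} if
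$$
\min\{\alpha,\beta\}\succ1\qquad\text{and}\qquad\alpha\beta\approx t.
$$
A subline is {\it rich\/} if it contains $\gtrsim\alpha$ points of $\cA$ and $\gtrsim\beta$ points of $\cB$.

\begin{lem}
\label{lem:Key}
Every critical sequence has a subsequence satisfying one of the following conditions.
\begin{itemize}
\item[(L)] There is a rich $\K$-subline with $\#\K\le(1+o(1))t$.
\item[(C)] We have $\alpha\approx\beta\approx Q$ for a power $Q$ of $p$, and an irreducible plane curve of degree $\lesssim1$ contains $(x,x^Q)$ for $\gtrsim Q$ elements $x$ of one of the sets $\cA$, $\cB$.
\end{itemize}
\end{lem}

The next three sections prove this lemma. In them we assume that $\alpha\ge\beta$, so that $\beta\approx t/\alpha\lesssim t^{1/2}\lesssim\alpha$. We say that $t$ has a {\it gap\/} if $\dist(t,P\Z)\prec P$ for a power $P$ of $p$ with $1<P\le2t$. If there is no gap, we may assume that, uniformly over the powers $P>1$ of $p$,
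\begin{equation}
\label{eq:nogap}
\dist(t,P\Z)\gtrsim\min\{P,t\}.
\end{equation}

\section{Orders with a Gap}

Assume that $t$ has a gap. Then
$$
t=\mu P'+\nu P'',\qquad 0<|\mu|\le|\nu|,\qquad|\mu\nu|\prec t,
$$
where $\{P',P''\}=\{1,P\}$. Put $k=\lceil7|\nu|/\beta\rceil$ and note that $|\mu|k\prec\alpha$.

\subsection{Covering by curves}
Let $d=\lceil(\alpha k/|\mu|)^{1/2}\rceil$. By counting coefficients, some nonzero polynomial of degree at most $\alpha/d$ in $x$ and at most $d$ in $y$ vanishes at all points $(a^{P'},a^{P''})$, $a\in\cA$. Assign each $a$ to one irreducible factor vanishing at its point. Give a factor of degrees $d_x,d_y$ the weight $h=|\mu|d_y+kd_x$. The sum of the weights is $O((\alpha|\mu|k)^{1/2})\prec\alpha$. Hence, for some fixed $\eta>0$, at least half of $\cA$ is assigned to factors which receive at least $t^\eta h$ elements.

Fix such a factor. Let $Z$ be the smooth projective model of its curve and let $\cA_Z$ be the set assigned to it. We identify each $a\in\cA_Z$ with a point of $Z$ above $(a^{P'},a^{P''})$. The functions $x,y$ on $Z$ are nonconstant and $h=|\mu|\deg x+k\deg y$. We use repeatedly that a function of degree $O(h)$ which vanishes on $\cA_Z$ is zero.

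Let $\cH$ be the span of the functions $x^iy^j$ with $0\le i<3|\mu|$ and $0\le j<2k$. Let $\cH_0$ be the span of those with $i<|\mu|$ and $j<k$. Then $\dim\cH\le6\dim\cH_0$, and $\cH$ embeds in $\F^{\cA_Z}$. For a variable $U$ put
$$
z_U(a)=\bigl((y(a)-U)^\nu/c(a)\bigr)^{\nu/|\nu|}.
$$
Consider the matrix with rows indexed by $\cA_Z$ whose columns are a basis of $\cH$ and its multiples by $z_U$. Its maximal minors have degree at most $|\nu|\dim\cH$ in $U$. For $b\in\cB$ and $U=b^{P''}+s$, by~\eqref{eq:pair} the vector $z_U$ is a constant multiple of
$$
(x-b^{P'})^{\pm\mu}\bigl(1-s/(y-b^{P''})\bigr)^{|\nu|}.
$$
So, modulo $s^k$, it multiplies the subspace $(x-b^{P'})^{|\mu|}(y-b^{P''})^k\cH_0$ of $\cH$ into $\cH[s]$. Each maximal minor therefore vanishes to order at least $k\dim\cH_0$ at each of $\beta$ points. Since $\beta k>6|\nu|$, all these minors are zero.

Thus there are $N,D\in\cH[U]$, not both zero, with $N=z_UD$ on $\cA_Z$. In fact neither is zero. We remove from $\cA_Z$ the $O(h)$ zeros of their leading coefficients and divide each polynomial by its leading coefficient.

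Define the height of a monic polynomial over $\F(Z)$ as the degree of the least common pole divisor of its coefficients. By Gauss's lemma the height is additive, and monic factors of a monic polynomial regular at a point are regular there. The function
$$
W(u)=(u^{P'}-x)^\mu\bigl(N(u^{P''})/D(u^{P''})\bigr)^{\nu/|\nu|}
$$
is a quotient of coprime monic polynomials of total height at most $7h$, regular on $\cA_Z$. It specialises to $(u-a)^t$ at every $a\in\cA_Z$.

\subsection{A product identity}
We claim that
\begin{equation}
\label{eq:W}
W(u)=\prod_j(u^{P_j}-y_j)^{n_j},\qquad y_j(a)=a^{P_j}\quad(a\in\cA_Z),
\end{equation}
with powers $P_j$ of $p$, integers $n_j\ne0$ and functions $y_j\in\F(Z)$ for which the roots $y_j^{1/P_j}$ are distinct.

We prove this by induction on the number of zeros and poles, for any such quotient $W\ne1$ specialising to $(u-a)^\lambda$ with $\lambda\in\Z$. Let $S$ be the largest power of $p$ for which $W$ is a function of $V=u^S$, and put $m=\lambda/S$. Write $W=N/D$ in lowest terms in $V$, and put $N_1=N'D-ND'\ne0$ and $D_1=ND$. Then $N_1/D_1$ specialises to $m/(V-a^S)$. Hence
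$$
m\bigl(D_1(V)N_1(V_1)-D_1(V_1)N_1(V)\bigr)=(V-V_1)N_1(V)N_1(V_1)
$$
holds at each $a\in\cA_Z$. The coefficients have degree $O(h)$, so it holds identically. It follows that $p\nmid m$ and $N_1/D_1=m/(V-y_1)$ for some $y_1\in\F(Z)$. So $V-y_1$ divides $N$ or $D$, and specialising gives $y_1(a)=a^S$. Removing the full power of this factor completes the induction.

Whenever $y_j$ is a $p$th power, we replace $(y_j,P_j,n_j)$ by $(y_j^{1/p},P_j/p,pn_j)$. So we may assume that $dy_j\ne0$, allowing $P_j<1$. The numbers $n_jP_j$ are nonzero integers, and
$$
\sum_jn_jP_j=t,\qquad\sum_j|n_j|\deg y_j\le7h.
$$
If $j\ne l$ and $P_j\le P_l$, then the nonzero function $y_j^{P_l/P_j}-y_l$ vanishes on $\cA_Z$. Hence $(P_l/P_j)\deg y_j\gg t^\eta h$, and so $P_l\gg t^\eta|n_j|P_j$. Therefore the $P_j$ are distinct, there are $O(1)$ of them, and
\begin{equation}
\label{eq:top}
1\le|n_j|P_j\le(1+o(1))t.
\end{equation}

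Let $p^v$ be the largest power of $p$ dividing all $n_j$. Put $m_j=n_j/p^v$ and $I=\{j:p\nmid m_j\}$. For $j\in I$ the number $p^vP_j$ is an integer, so by~\eqref{eq:top}
\begin{equation}
\label{eq:ratio}
P_l/P_j\le(1+o(1))t,\qquad j,l\in I.
\end{equation}
For $b,b'\in\cB$, the function $W(b)/W(b')$ has degree $O(h)$ and is constant on $\cA_Z$ by~\eqref{eq:pair}. So it is constant. Taking a $p^v$th root and a logarithmic derivative, we find a differential $\omega$ on $Z$ such that
\begin{equation}
\label{eq:dlog}
\sum_{j\in I}\frac{m_j\,dy_j}{y_j-w_j}=\omega
\end{equation}
for every point $w=(b^{P_j})_{j\in I}$ with $b\in\cB$.

\subsection{Cancellation of poles}
After clearing denominators, \eqref{eq:dlog} is a system of equations in $w$ of degree at most $\#I$. By B\'ezout's inequality its solution set has $O(1)$ irreducible components, each of degree $O(1)$. One of them, $Y$, contains the points of $\gg\beta$ elements of $\cB$. No coordinate is constant on $Y$.

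Let $w$ be a generic point of $Y$. Each zero of $y_j-w_j$ is then a generic point of $Z$. It is a simple zero, and $\omega$ and all $y_l$ are regular there. By~\eqref{eq:dlog}, it must also be a zero of $y_l-w_l$ for another $l\in I$. We then call $j$ and $l$ {\it linked}. For linked indices, the image $\Gamma_{jl}$ of $Z$ under $(y_j,y_l)$ has $(w_j,w_l)$ as a generic point, so its closure is that of a projection of $Y$. Thus $\Gamma_{jl}$ has degree $O(1)$ and contains $(b^{P_j},b^{P_l})$ for $\gg\beta$ elements $b\in\cB$.

For given $P_j,P_l$ there are only $O(1)$ such curves, since any two have $O(1)$ common points. So the numbers $P_j$, $j\in I$, the links and the curves $\Gamma_{jl}$ can be chosen in $(\log t)^{O(1)}$ ways. We now let $Z$ vary. The union $\cA'$ of the sets $\cA_Z$ that give one particular choice has $\gtrsim\alpha$ elements.

Suppose that some index is linked to two others. By~\eqref{eq:ratio}, two of these three indices satisfy $1<Q=P_l/P_j\ll t^{1/2}$. The image of $Z$ under $(y_j,y_l)$ is one of the two given curves, or a component of the curve obtained by eliminating their common variable. So it is one of $O(1)$ irreducible curves of degree $O(1)$. It is not the curve $y_l=y_j^Q$, because $dy_l\ne0$. Hence $\alpha\lesssim\#\cA'\ll Q$, and so $\alpha\approx\beta\approx Q$. Applying a power of Frobenius to the most popular of these curves, we obtain (C).

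Otherwise, take two linked indices with $P_j<P_l$. The functions $y_j-w_j$ and $y_l-w_l$ have the same zeros. So both coordinates on $\Gamma_{jl}$ are separable with one-point generic fibres, and $\Gamma_{jl}$ is the graph of a M\"obius map. The elements $x$ with $(x^{P_j},x^{P_l})\in\Gamma_{jl}$ lie on a subline over the field of $P_l/P_j$ elements. By~\eqref{eq:ratio} we obtain (L).

\section{Orders without a Gap: Large Characteristic}

Assume~\eqref{eq:nogap} and $p\succ1$. We prove (C).

\subsection{Parameters}
Choose $Q=p^s$ with $Q\lesssim\beta\prec pQ$. Then $s=O(1)$. By~\eqref{eq:nogap} there is an integer $\sigma\approx p$ with
$$
4\sigma p^i\le\min\{\dist(t,p^{i+1}\Z),\beta\},\qquad0\le i<s.
$$
Put
$$
J=\left\lceil\frac{66t}{\alpha\sigma^s}\right\rceil,\quad
k=\left\lceil\frac{\beta}{2Q}\right\rceil,\quad
D=(J+1)Q,\quad
e=\left\lceil\frac{8D}{\alpha}\right\rceil,
$$
and $\lambda=e-t$. Then $J,k\lesssim\beta/Q$, $D\approx\beta$ and $e\lesssim1$. Since $\dist(t,pQ\Z)\succ\beta$, the $p$-adic digits $\lambda_i$ of $\lambda$ satisfy
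\begin{equation}
\label{eq:digits}
\sigma\le\lambda_i\le p-\sigma\quad(i<s),\qquad J+k\le\lambda_s\le p-k.
\end{equation}
Let $\cJ$ be the set of $j=\sum_{i\le s}j_ip^i$ with $0\le j_i<\sigma$ for $i<s$ and $0\le j_s\le J$. All its elements are less than $D$.

\subsection{An annihilating operator}
We work with vectors indexed by $(u,v)\in\cB^2$ and put $f=(T-u)(T-v)$. We claim that the vectors
\begin{equation}
\label{eq:vectors}
u^i\partial^{[j]}f^\lambda,\qquad0\le i<e,\quad0\le j\le D,
\end{equation}
have rank at most $33te/\alpha$ over $\F(T)$.

Put $z=f^t/(c'(u)c'(v))$. For $a\in\cA$, all entries of $z(a)$ equal $c(a)^2$. By the Leibniz rule the rank in question is that of the vectors $\partial^{[j]}Y_i$, where
$$
Y_i=u^if^ez^{-1}\prod_{a\in\cA}(T-a)^{-e}.
$$
Let $\cV\subseteq\F^{\cB^2}$ consist of the polynomials of degree less than $2e$ in each of $u,v$. At $T=a+x$, the vector $f^ez^{-1}$ is a constant multiple of
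$$
(a-u)^e(a-v)^e\Bigl(1+\frac{x}{a-u}\Bigr)^\lambda\Bigl(1+\frac{x}{a-v}\Bigr)^\lambda.
$$
So the principal part of $Y_i$ at $a$ has coefficients in $\cV$, and the same holds for $\partial^{[j]}Y_i$.

Suppose that $n$ of these vectors are independent modulo $\F(T)\cV$. Adjoin a basis of $\cV$, multiply each row by the corresponding entry of $zf^D$, and take a nonzero maximal minor. Its entries have no finite poles outside $\cA$, and column operations remove the poles at any $a\in\cA$. So the minor is a polynomial. Estimating its degree, we find
$$
0\le4e^2(2t+2D)+n(2D+2e-\alpha e)\le16te^2-n\alpha e/2.
$$
Thus the rank is at most $32te/\alpha+4e^2$, which proves the claim.

Multiplied by $f^{D-\lambda}$, the vectors~\eqref{eq:vectors} have polynomial entries of degree at most $2D$. The number of them with $j\in\cJ$ is at least twice the rank. We seek a relation between these with coefficients of degree at most $2D$. It is enough to impose it on a basis of the rows, and each row gives at most $4D+1$ linear conditions, so a nontrivial relation exists. Hence there are $\Phi_j\in\F[T,u]$, not all zero, with $\deg_T\Phi_j\le2D$, $\deg_u\Phi_j<e$ and
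\begin{equation}
\label{eq:operator}
\sum_{j\in\cJ}\Phi_j(T,u)\,\partial^{[j]}f^\lambda=0\qquad\text{on }\cB^2.
\end{equation}
Let $j^*$ be the largest index with $\Phi=\Phi_{j^*}\ne0$.

\subsection{Zeros of the leading coefficient}
We show that
\begin{equation}
\label{eq:order}
\ord_{T=b}\Phi(T,b)\ge\beta/2
\end{equation}
for every $b\in\cB$ with $\Phi(T,b)\ne0$. This excludes fewer than $e$ elements.

Put $x=T-b$ and $\cD=\sum_j\Phi_j(T,b)\partial^{[j]}$. Let $w$ be the largest of the numbers $j-\ord_x\Phi_j(T,b)$, and let $\gamma_j$ be the coefficient of $x^{j-w}$ in $\Phi_j(T,b)$. Some $\gamma_j$ is nonzero, and this is possible only for $w\le j\le j^*$. We have
$$
\cD x^\rho=I(\rho)x^{\rho-w}+\text{higher powers},\qquad I(\rho)=\sum_j\gamma_j\binom\rho j.
$$
For $v\in\cB\setminus\{b\}$, the relation~\eqref{eq:operator} gives
$$
\sum_{l\ge0}\binom\lambda l(b-v)^{-l}\,\cD x^{\lambda+l}=0.
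$$
The coefficient of $x^{\lambda-w+l}$ here is a polynomial in $(b-v)^{-1}$ of degree at most $l$. It has $\beta-1$ roots. So for $l\le\beta-2$ its top coefficient $\binom\lambda lI(\lambda+l)$ vanishes.

Take $l=\sum_{i\le s}l_ip^i$ with $0\le l_i<\sigma$ for $i<s$ and $0\le l_s<k$. Then $l\le3\beta/4$. By~\eqref{eq:digits} we have $\binom\lambda l\ne0$, and there are no carries in $\lambda+l$. Hence
$$
\sum_{j\in\cJ}\gamma_j\prod_{i\le s}\binom{\lambda_i+l_i}{j_i}=0.
$$
For $i<s$, the $\sigma\times\sigma$ matrix with entries $\binom{\lambda_i+l_i}{j_i}$ is invertible. So for any fixed $j_0,\ldots,j_{s-1}$ the polynomial $\sum_{j_s}\gamma_j\binom X{j_s}$ vanishes at $\lambda_s,\ldots,\lambda_s+k-1$. Choose these digits so that it is nonzero, and let $j^-\le j^+$ be the extreme values of $j_s$ that occur. The polynomial is $\binom X{j^-}$ times a polynomial of degree $j^+-j^-$. The first factor does not vanish at the $k$ points, by~\eqref{eq:digits}. So $j^+-j^-\ge k$. Therefore $\ord_x\Phi(T,b)\ge j^*-w\ge kQ$, which gives~\eqref{eq:order}.

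\subsection{The curve}
The orders in~\eqref{eq:order} have sum $\gg\beta^2$. The factors of $\Phi$ not involving $u$ contribute at most $2D\lesssim\beta$. So $e>1$, whence $\alpha<8D$ and $\alpha\approx\beta$. Moreover, since $e\lesssim1$, one irreducible factor of $\Phi$ contributes $\gtrsim\beta^2$.

Write this factor as $\Psi(T^R,u)$, where $R$ is a power of $p$ and $\Psi(X,u)$ has $\partial\Psi/\partial X\ne0$. Let $m_b=\ord_{X=b^R}\Psi(X,b)$. The coprime polynomials $\Psi$ and $\partial\Psi/\partial X$ meet at $(b^R,b)$ with multiplicity at least $m_b-1$. By B\'ezout's theorem on $\PP^1\times\PP^1$,
$$
\beta^2\lesssim R\sum_bm_b\le R\,\#\{b:m_b>0\}+4De.
$$
Since $R\le2D\approx\beta$, we get $R\approx\beta$ and $\#\{b:m_b>0\}\gtrsim\beta$. Finally, $\deg\Psi\le2D/R+e\lesssim1$. This is (C).

\section{Orders without a Gap: Small Characteristic}

Assume~\eqref{eq:nogap} and $p\lesssim1$. Again we prove (C). Fix a sufficiently small $\eta>0$ and put $r=\lceil2/\eta\rceil$.

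\subsection{Spaces of coefficients}
We work in the algebra of $\F$-valued functions of $(u_1,\ldots,u_r)\in\cB^r$. A product of subspaces means the span of the products. We write $\cU\sqsubseteq\cV$ if $\cU\subseteq\cW\cV$ for a space $\cW$ whose dimension is bounded in terms of $r$.

Put $f(T)=\prod_i(T-u_i)$ and let $\Delta$ be the resultant of $f$ and $f'$. For $N\ge0$, let $\cC(N)$ be the span of the coefficients of $f^N$. Let $\cP(N)$ be the space of polynomials of degree at most $N$ in each $u_i$. Clearly
$$
1\in\cC(N)\subseteq\cP(N),\quad\cC(N+N')\subseteq\cC(N)\cC(N'),\quad\cP(2N)\sqsubseteq\cP(N).
$$

\begin{lem}
\label{lem:Rules}
Let $N,N'\ge0$ and let $P$ be a power of $p$ dividing $N'$.
\begin{itemize}
\item[(i)] If $rN'<\alpha P$ and $N\equiv N'\pmod t$, then $\cC(N')\sqsubseteq\cC(N)$.
\item[(ii)] If $N<P$, then $\cC(N)\cC(N'+rP)\sqsubseteq\cC(N+N')$.
\item[(iii)] If $N<P$, then $\Delta^P\cC(N')\sqsubseteq\cP(P)\cC(N+N')$.
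\end{itemize}
\end{lem}

\begin{proof}
(i) As a polynomial in $T^P$, $f^{N'}$ has degree less than $\alpha$. So $\cC(N')$ is spanned by the values $f(a)^{N'}$, $a\in\cA$. By~\eqref{eq:pair}, each is a scalar multiple of $f(a)^N\prod_ic'(u_i)^{(N'-N)/t}$.

(ii) For $j\le rN$, the Leibniz rule applied to $f^{N+N'}f^{-N'}$ gives
$$
f^{N'+rP}\partial^{[j]}f^N=\sum_{0\le l\le j/P}\bigl(\partial^{[j-lP]}f^{N+N'}\bigr)\bigl(f^{N'+rP}\partial^{[lP]}f^{-N'}\bigr).
$$
Here $l<r$, so the last bracket is a polynomial in $T$ and the $u_i^P$, of degree at most $r$ in each $u_i^P$. It remains to note that every coefficient of $f^N$ is an $\F[T]$-linear combination of the $\partial^{[j]}f^N$.

(iii) The coefficients of $f^{N'+P}$ and $f^{N'+P-1}f'$ lie in $\cP(P)\cC(N+N')$. Since
$$
f^{P-1}f'=\sum_i(T-u_i)^{P-1}\prod_{l\ne i}(T-u_l)^P,
$$
we have $\partial^{[P-1]}(f^{N'+P-1}f')=f^{N'}(f')^P$, whose coefficients thus lie there too. Now write $\Delta=g_1f+g_2f'$ with polynomials $g_1,g_2$ of bounded degree, and take the $P$th power.
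\end{proof}

\subsection{Exchanging blocks of digits}
Choose powers $Q\approx\beta$ and $R\approx t^\eta$ of $p$ with $Q\ge4rt/\alpha$. Write
$$
t+L+Q\mu=H,\qquad0\le L<Q,\quad0\le\mu<R,\quad QR\mid H.
$$
By~\eqref{eq:nogap} we have $\mu\ne0$. Put
$$
\mu_1=R-\mu,\qquad\mu_2=\mu+(r-1)R+r,\qquad H'=H+(r-1)QR.
$$
Since $t+L=Q\mu_1+(H-QR)$, parts (ii) and (i) of Lemma~\ref{lem:Rules}, with $P=QR$ and $P=Q$ respectively, give
\begin{equation}
\label{eq:ex1}
\cC(Q\mu_1)\cC(H')\sqsubseteq\cC(t+L)\sqsubseteq\cC(L).
\end{equation}

Let $E\ge1$ be the least power of $p$ with $\alpha E>r^2QR$, and let $0\le e<E$ satisfy $E\mid L+e$. Then $E\lesssim R$. By~\eqref{eq:nogap} there is a power $E'\approx E$ of $p$ with $\dist(t,E'\Z)\ge E$. As $\eta$ is small, $E'\mid Q$. So $L=L_0+L_1$ with $E'\mid L_1$ and $0\le L_0\le E'-E$. In particular, $L_0+e<E'$ and $L+e<Q$. By part (iii),
\begin{equation}
\label{eq:ex2}
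\Delta^{E'}\cC(L)\subseteq\Delta^{E'}\cP(E')\cC(L_1)\sqsubseteq\cP(E')\cC(L+e).
\end{equation}
The number $N=H'+e-t=L+e+Q(\mu_2-r)$ is divisible by $E$ and is at most $rQR$. So parts (ii) and (i), with $P=Q$ and $P=E$, give
\begin{equation}
\label{eq:ex3}
\cC(L+e)\cC(Q\mu_2)\sqsubseteq\cC(N)\sqsubseteq\cC(H'+e)\subseteq\cP(e)\cC(H').
\end{equation}
Combining~\eqref{eq:ex1}, \eqref{eq:ex2} and~\eqref{eq:ex3}, we obtain
$$
\Delta^{E'}\cC(Q\mu_1)\cC(Q\mu_2)\cC(L)\sqsubseteq\cP(E')\cC(L).
$$
The space $\cC(L)$ appears on both sides, so this can be applied $r$ times. Hence for $i=1,2$,
\begin{equation}
\label{eq:absorb}
\Delta^{rE'}\cP(E')\cC(Q\mu_i)^r\sqsubseteq\cP(E')\cC(L).
\end{equation}
If $\alpha\succ\beta$, then $E=1$ and $e=0$ for small $\eta$. In this case~\eqref{eq:ex2} is not needed, and we get
\begin{equation}
\label{eq:absorb0}
\cC(Q\mu_i)^r\sqsubseteq\cC(L).
\end{equation}

\subsection{Counting dimensions}
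Let $\nu(m)$ be the number of $j$ with $\binom mj\not\equiv0\pmod p$. It is the product of $d+1$ over the digits $d$ of $m$. We claim that
\begin{equation}
\label{eq:nu}
\nu(\mu_1)\nu(\mu_2)\gtrsim R.
\end{equation}
Let $S$ be a power of $p$ with $r<S\le R$. The least residues of $\mu_1$ and $\mu_2$ modulo $S$ have sum $r$ or $S+r$. In the first case $\dist(t,QS\Z)\le(r+1)Q$, so $S\lesssim1$ by~\eqref{eq:nogap}. So the sum is $S+r$ for all $S$ from some $S_0\lesssim1$ up to $R$. In this range the digits of $\mu_1$ and $\mu_2$ add up to $p-1$. As $(d+1)(p-d)\ge p$, we get~\eqref{eq:nu}.

Choose $m\in\{\mu_1,\mu_2\}$ with $\nu(m)\gtrsim R^{1/2}$. Let $g(X)=\prod_i(X-v_i)$ with variables $v_1,\ldots,v_r$, and take distinct $\xi_1,\ldots,\xi_r\in\F$. If all $\binom m{j_l}$ are nonzero, then in the local ring at $(\xi_1,\ldots,\xi_r)$ the polynomial
$$
\prod_{l=1}^r\bigl(\partial^{[j_l]}g^m\bigr)(\xi_l)
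$$
is a unit times $\prod_l(v_l-\xi_l)^{m-j_l}$. So these $\nu(m)^r$ polynomials are linearly independent. They have degree $O(R)$, and the substitution $v_i=u_i^Q$ maps them into $\cC(Qm)^r$. By the choice of $r$,
$$
\nu(m)^r\gtrsim t\succ rQ\ge\dim\cC(L).
$$

Since $R\prec\beta$, the polynomials remain independent on $\cB^r$. This rules out~\eqref{eq:absorb0}, so $\alpha\approx\beta$.

Now suppose that the functions $u^i(u^Q)^j$ with $0\le i,j\le C\max\{E',R\}$ are independent on $\cB$, where $C$ is large in terms of $r$. Then their products in the $r$ variables are independent on $\cB^r$. So the left side of~\eqref{eq:absorb} with $\mu_i=m$ has dimension at least $\nu(m)^r\dim\cP(E')$, which is impossible. Hence all points $(b,b^Q)$, $b\in\cB$, lie on a curve of degree $\lesssim t^\eta$.

We let $\eta$ tend to zero sufficiently slowly along the sequence and take the most popular irreducible component. This gives (C) and completes the proof of Lemma~\ref{lem:Key}.

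\section{From Curves to Sublines}

We make the following observation. Let $y,y'$ be functions of degree $\lesssim1$ on a smooth projective curve. Suppose that for $\succ1$ pairs $(w,w')$ the functions $y-w$ and $y'-w'$ have the same zeros, all simple. Then
\begin{equation}
\label{eq:Mob}
y'=M(y)\quad\text{for a M\"obius map }M,
\end{equation}
and so $w'=M(w)$ for these pairs. Indeed, the image of $(y,y')$ has $\lesssim1$ singular points, so one of the pairs is a nonsingular point. On the normalisation of the image, both $y-w$ and $y'-w'$ then have a single simple zero.

\begin{lem}
\label{lem:Curve}
A critical sequence satisfying {\rm (C)} has a rich $\K$-subline with $\#\K\lesssim t$.
\end{lem}

\begin{proof}
By symmetry, we may assume that the curve $\Gamma$ in (C) belongs to $\cA$. If $(a,a^Q)\in\Gamma$, then $(a^Q,a^{Q^2})$ lies on a Frobenius conjugate of $\Gamma$. So $\gtrsim Q$ of the points $(a,a^Q,a^{Q^2})$ lie on an irreducible space curve of degree $\lesssim1$ which projects onto these two curves. Let $Z$ be its smooth model.

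Write the coordinates on $Z$ as $y_i^{s_i}$, $i=0,1,2$, where $dy_i\ne0$ and $s_i\lesssim1$ is a power of $p$. Put $P_i=Q^i/s_i$ and $d_i=\deg y_i$. The ratio of the separable degrees of the two coordinates is the same on $\Gamma$ and on its conjugate, so
\begin{equation}
\label{eq:geom}
d_0d_2=d_1^2.
\end{equation}

By the pigeonhole principle there are integers $\mu_i$, not all zero, with $|\mu_i|\le t^{1/3}$ and $t\mid\mu_0+\mu_1Q+\mu_2Q^2$. Put $n_i=\mu_is_i$. For $b,b'\in\cB$, the function
$$
\prod_{i=0}^2\left(\frac{y_i-b^{P_i}}{y_i-(b')^{P_i}}\right)^{n_i}
$$
has degree $\lesssim t^{1/3}\prec Q$. By~\eqref{eq:pair} it takes one value at $\gtrsim Q$ points, so it is constant. Let $F_i(b)$ be the divisor of zeros of $y_i-b^{P_i}$. Then $\sum_in_iF_i(b)$ is independent of $b$. A given point occurs in these divisors for at most three $b$, so
$$
n_0F_0(b)+n_1F_1(b)+n_2F_2(b)=0.
$$

The genus of $Z$ is $\lesssim1$. By the Riemann--Hurwitz formula, the divisors $F_i(b)$ are reduced for all but $\lesssim1$ elements $b$. If the indicator functions of three nonempty sets are linearly dependent, then two of the sets coincide or one is the disjoint union of the others. The second possibility would make one $d_i$ the sum of the other two. This contradicts~\eqref{eq:geom}, as the equations $X^2\pm X\pm1=0$ have no rational roots.

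So, for some $i<j$, we have $F_i(b)=F_j(b)$ for $\gtrsim\beta$ such elements $b$. By~\eqref{eq:Mob} there is a rich subline over the field of $P_j/P_i\lesssim Q^2\approx t$ elements.
\end{proof}

\begin{lem}
\label{lem:Half}
Let a critical sequence satisfy {\rm (C)}, with $\cA,\cB\subseteq\K$ and $\#\K\approx t$. Suppose that $\chi(a-b)=v_aw_b$ on $\cA\times\cB$ for a nontrivial character $\chi$ of $\K^*$ and weights of modulus $1$. Then there is a rich subline over a proper subfield of $\K$.
\end{lem}

\begin{proof}
Again we may assume that the curve belongs to $\cA$. We extract $p$th roots of its coordinate functions as far as possible and conjugate by a power of Frobenius. This gives a power $R\approx t^{1/2}$ of $p$ and an irreducible curve $\Gamma$ with equation $\Phi(x,y)=0$, of degree $\lesssim1$, on which $dx,dy\ne0$. It contains $(a,a^R)$ for $\gtrsim R$ elements $a\in\cA$. Neither partial derivative of $\Phi$ vanishes on $\Gamma$.

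Put $S=R^2/\#\K\approx1$, so that $a^{R^2}=a^S$. Let $\Phi^{(R)}$ be obtained by raising the coefficients of $\Phi$ to the power $R$. If $S>1$, then B\'ezout's theorem gives $\Phi^{(R)}(y,x^S)=0$ on $\Gamma$, and differentiating gives $dy=0$. If $S<1$, we similarly get $\Phi^{(R/S)}(y^{1/S},x)=0$ and $dx=0$. Hence $\#\K=R^2$.

The points $(x,x^R)$, $x\in\K$, are the rational points of an $\F_R$-structure on the plane, for which $x$ and $y$ are conjugate. The curve $\Gamma$ has more than $(\deg\Gamma)^2$ rational points, so it is defined over $\F_R$. Put
$$
\Sigma(b,b')=\sum_{x\in\K,\ (x,x^R)\in\Gamma}\chi(x-b)\overline\chi(x-b').
$$
Then $|\Sigma(b,b')|\lesssim R$, while
$$
\sum_{b,b'\in\cB}|\Sigma(b,b')|\ge\sum_{a\in\cA,\ (a,a^R)\in\Gamma}\Bigl|\sum_{b\in\cB}\overline{w_b}\chi(a-b)\Bigr|^2\gtrsim R\beta^2.
$$

On the smooth model of $\Gamma$, for all but $\lesssim1$ elements $b$, the zeros of $x-b$ and $y-b^R$ are simple and are not poles of $x$ or $y$. Suppose that for such $b$ the two zero sets differ. Then for all but two $b'$, Lemma~\ref{lem:Weil} applies to $(x-b)/(x-b')$ and gives $|\Sigma(b,b')|\lesssim R^{1/2}$. So the zero sets must agree for $\gtrsim\beta$ such $b$. By~\eqref{eq:Mob} there is a rich $\F_R$-subline.
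\end{proof}

\begin{lem}
\label{lem:Rich}
Every critical sequence has a subsequence with a rich $\K$-subline such that $\#\K^*$ divides $t$.
\end{lem}

\begin{proof}
By Lemmas~\ref{lem:Key} and~\ref{lem:Curve} there is a rich $\K$-subline with $\#\K\lesssim t$. We restrict both sets to it and apply a M\"obius map, losing at most one further point. So we may assume that $\cA,\cB\subseteq\K$. The cross-ratios now lie in the subgroup of $\K^*$ of order $h=\gcd(t,\#\K^*)$.

Suppose that this subgroup is proper, and let $\chi$ be a nontrivial character trivial on it. Then $\chi(a-b)=v_aw_b$, and Lemma~\ref{lem:Char}(i) gives
\begin{equation}
\label{eq:Vin}
\alpha\beta\le\#\K.
\end{equation}
So $\#\K\approx t$. Choose a multiple $t'$ of $h$ with $p\nmid t'$ and $\#\K/8\le t'\le\#\K/2$. Our sets form a critical sequence of $t'$-pairs, and we apply Lemma~\ref{lem:Key} to it.

In case (L) we get a rich subline over a field smaller than $\K$, which we intersect with $\PP^1(\K)$. In case (C) we use Lemma~\ref{lem:Half}. In both cases we obtain a rich subline over a proper subfield $\K_0$ of $\K$. Since $\#\K_0\lesssim t^{1/2}$, the inequality~\eqref{eq:Vin} fails for $\K_0$ and the points on this subline. Hence $\#\K_0^*$ divides $t$.
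\end{proof}

\section{Large Sumsets in Multiplicative Subgroups}

\begin{thm}
\label{thm:Inverse}
For every $\varepsilon>0$ there is $c>0$ with the following property. Let $\cG$ be a subgroup of order $t\ge1/c$ in the multiplicative group of any finite field, and let $\cA+\cB\subseteq\cG$, where
$$
\min\{\#\cA,\#\cB\}\ge t^\varepsilon\qquad\text{and}\qquad\#\cA\,\#\cB\ge t^{1-c}.
$$
Then there are a subfield $\K$ with $\K^*\subseteq\cG$ and a $\K$-subline which contains at least $99\%$ of each of the sets $\cA$ and $-\cB$.
\end{thm}

\begin{proof}
Take a sequence of counterexamples with $c\to0$, and replace $\cB$ by $-\cB$. Then $\cA,\cB$ form a $t$-pair with $\#\cA\,\#\cB\gtrsim t$. Assume that $\#\cA\ge\#\cB$ and put
$$
\beta=\min\{\#\cB,\lfloor t^{1/2}\rfloor\},\qquad\alpha=\min\{\#\cA,\lfloor t/\beta\rfloor\}.
$$
Then $\alpha\ge\beta\succ1$ and $\alpha\beta\approx t$. So Lemma~\ref{lem:Rich} applies to any subsets of sizes $\approx\alpha$ and $\approx\beta$. It gives a $\K$-subline $\cL$ with $\K^*\subseteq\cG$ which contains $\gtrsim\alpha$ points of $\cA$ and $\gtrsim\beta$ points of $\cB$. Take $\cL$ maximal under inclusion among such sublines.

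By assumption, more than $1\%$ of one of the two sets lies outside $\cL$. Apply Lemma~\ref{lem:Rich} to a subset of this part and a subset of the part of the other set inside $\cL$. We get a $\K'$-subline $\cL'\not\subseteq\cL$ with $(\K')^*\subseteq\cG$ and $\#(\cL\cap\cL')\gtrsim\beta$.

Both $\K$ and $\K'$ have $\gtrsim\alpha$ elements, and $\K_0=\K\cap\K'$ has $\gtrsim\beta$ elements. Since $\K^*(\K')^*\subseteq\cG$,
$$
\frac{\#\K\,\#\K'}{\#\K_0}\ll t\approx\alpha\beta\lesssim\min\{\#\K,\#\K'\}\,\#\K_0.
$$
As $\#\K_0\succ1$, both fields have degree at most $2$ over $\K_0$. So one contains the other, and the same holds for $\cL$ and $\cL'$. This contradicts the maximality of $\cL$.
\end{proof}

For example, let $q\equiv1\pmod4$ be a prime power which is not a square. Split a clique of the Paley graph of order $q$ into halves $\cA$ and $-\cB$. Proper subfields of $\F_q$ have at most $q^{1/3}$ elements. So Theorem~\ref{thm:Inverse} shows that the clique number is $O(q^{1/2-c})$ for some $c>0$, with both constants absolute.

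\section{Decompositions of Multiplicative Subgroups}

\begin{thm}
\label{thm:Decomp}
Let $\cG\subseteq\F_q^*$ be a subgroup of order $t$ such that $\cG\cup\{0\}$ is not a field. Then every nontrivial sumset $\cA+\cB\subseteq\cG$ satisfies
$$
\#(\cA+\cB)\le(3/4+o(1))t
$$
as $t\to\infty$, uniformly in $q$. Consequently, there is an absolute constant $t_0$ such that a multiplicative subgroup of order at least $t_0$ in a finite field is a nontrivial sumset if and only if it is the multiplicative group of a subfield.
\end{thm}

\begin{proof}
We may assume that $\alpha=\#\cA\ge\beta=\#\cB$ and $\#(\cA+\cB)\ge0.6t$, so $\alpha\beta\ge0.6t$. Let $\varepsilon>0$ be a small absolute constant.

{\it Case 1: $\beta\ge t^\varepsilon$.} Let $\cL=g(\PP^1(\K))$ be given by Theorem~\ref{thm:Inverse}. Put $R=\#\K$, $\cA_0=\cA\cap\cL$ and $\cB_0=(-\cB)\cap\cL$. The last two sets are disjoint, so each has at most $R-1$ elements. In particular, $R\to\infty$. The group $\cG$ is a union of at least two cosets of $\K^*$. We show that
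\begin{equation}
\label{eq:two}
\#\cA_0\,\#\cB_0\le t\qquad\text{and}\qquad\#(\cA_0-\cB_0)\le(1/2+o(1))t.
\end{equation}
There are at most $0.02\alpha\beta$ other pairs $(a,b)$, so~\eqref{eq:two} contradicts $\#(\cA+\cB)\ge0.6t$.

If $\infty\in\cL$, then the finite points of $\cL$ form an affine $\K$-line. So $\cA_0-\cB_0$ lies in one coset of $\K^*$ and has at most $t/2$ elements. Hence some point of $\cA$ or $-\cB$ is off this line. Its differences with $\cB_0$ or $\cA_0$, respectively, lie in distinct cosets of $\K^*$. This gives the first inequality in~\eqref{eq:two}.

If $\infty\notin\cL$, then an affine $\K$-line meets $\cL$ in at most two points. So the differences between one point of $\cL$ and the others lie in distinct cosets of $\K^*$, which again gives the first inequality. Up to an affine map, $\cL$ consists of $0$ and the points $1/(x-\theta)$, $x\in\K$, where $\theta\notin\K$.

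If $\theta$ has degree greater than $2$ over $\K$, then the coset of
$$
\frac1{x-\theta}-\frac1{y-\theta}=\frac{y-x}{(x-\theta)(y-\theta)}
$$
determines $\{x,y\}$, also when $\infty$ is allowed. So each coset contains at most two differences.

If $\theta$ has degree $2$, then up to a translation $\cL$ is a circle $z^{R+1}=\rho$. At most $R+1$ ordered pairs $(z,z')$ have their difference in a given coset. The involution $(z,z')\mapsto(-z',-z)$ preserves the difference and fixes at most two of these pairs. So each coset contains at most $(R+3)/2$ differences. This proves~\eqref{eq:two}.

{\it Case 2: $\beta<t^\varepsilon$.} Here $\alpha\gg t^{1-\varepsilon}$, so Lemma~\ref{lem:SP} applies with $\delta$ a difference of two elements of $\cB$. We get a subfield $\K$ of size $R\le t^{1+O(\varepsilon)}$ such that $\cG$ is covered by $m\le t^{O(\varepsilon)}$ lines $\gamma\K$.

For distinct $b,b'\in\cB$, there are at most $m^2$ elements $a$ for which $a+b$ and $a+b'$ lie on different lines. For all other $a\in\cA$, both lie on $(b'-b)\K$. Fix $b$. Since $\alpha>2m^2$, this line is the same for all $b'$. It contains all but $m^2\beta$ elements of $\cA+\cB$, and hence more than half of $\cG$. As it meets $\cG$ in a coset of $\cG\cap\K$, we conclude that $\cG\subseteq\K^*$ and that the line is $\K$. Translating by $\pm b$, we may assume that $\cA,\cB\subseteq\K$.

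Let $d\ge2$ be the index of $\cG$ in $\K^*$, and put $k=\min\{\beta,\lceil\log_2R\rceil\}$. By Lemma~\ref{lem:Char}(ii),
$$
\alpha\beta\le\beta Rd^{-k}+O(\beta kR^{1/2})=(\beta d^{1-k}+o(1))t.
$$
We have $\beta d^{1-k}\le3/4$ unless $d=\beta=2$. In that case we may take $\cB=\{0,\delta\}$. A square $x$ for which $x+\delta$ and $x-\delta$ are non-squares is not in $\cA+\cB$. By Lemma~\ref{lem:Char}(ii) there are $(1/4+o(1))t$ such $x$. This proves the bound.

Finally, let $\K$ be a field with at least $5$ elements. Take $\cA\subseteq\K$ with two elements if $p$ is odd and with three if $p=2$, and let $\cB=\K\setminus(-\cA)$. No nonzero translation preserves $\cA$, so $\cA+\cB=\K^*$.
\end{proof}

\section{Comments}

The constant $3/4$ is best possible. Let $\cG$ be the group of squares in a field of odd order, $\cB=\{0,1\}$ and $\cA=\cG\cap(\cG-1)$. Then Lemma~\ref{lem:Char}(ii) gives $\#(\cA+\cB)=(3/4+o(1))t$.

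Some lower bound on $t$ is needed, since for $i^2=-1$ and odd $p$ we have
$$
\{1,-1,i,-i\}=\{0,-1-i\}+\{1,i\}.
$$
We have not computed $t_0$ or the exponent $c$ in Theorem~\ref{thm:Inverse}. It would be interesting to list all exceptions of small order, as is done for prime fields in~\cite{RT}. One may also ask whether the exponent $2/5$ of~\cite{Coch} holds in every finite field away from sublines.

\end{document}
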